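\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\SF}{\mathrm{SF}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\setlist{nosep}

\title{From Factor Two to Factor One:\\ Survivable Network Design with Parallel Edges and Large Requirements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Survivable Network Design Problem (SNDP) with parallel edges. Each pair of vertices requests some number of edge-disjoint paths, and the task is to meet all requests by buying copies of edges at minimum cost. Jain's factor $2$ is the best known guarantee for this problem. Ratios that tend to $1$ as the connectivity grows were known when all terminals have the same requirement. For general requirements, no ratio below $2$ was known under any constant lower bound on the requirements.

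We give a deterministic $\bigl(1+O((\log k/k)^{1/7})\bigr)$-approximation for all instances whose nonzero requirements are at least $k$. Costs and requirements are otherwise arbitrary, Steiner vertices are allowed, and the ratio does not depend on the size of the graph. More generally, on every instance we find a solution of cost at most $1+\eps$ times the value of the cut relaxation plus $\mathrm{poly}(1/\eps)$ times the cost of merely connecting the demand pairs.

The main tool is a rounding theorem that does not refer to requirements at all. Any fractional graph can be replaced by an integral one that is at least as large on \emph{every} cut, at $1+\eps$ times its cost plus $\mathrm{poly}(1/\eps)$ times the cost of a minimum spanning tree.
\end{abstract}

\section{Introduction}

Many network design problems ask for the cheapest way to place enough edges in every cut of a graph. The classical general formulation is the Survivable Network Design Problem. We are given a connected undirected graph $G=(V,E)$, costs $c\in\R^E_{\ge0}$, and a requirement $r(u,v)\in\Z_{\ge0}$ for each pair of vertices. Pairs with $r(u,v)>0$ are \emph{demand pairs}, and their vertices are \emph{terminals}. The task is to buy edges of minimum total cost so that each pair $u,v$ is joined by $r(u,v)$ edge-disjoint paths. In this paper, as in~\cite{GB93,AKR95}, an edge may be bought several times and every copy is paid for. We write SNDP for this version. Its solutions are the integral points of the \emph{cut relaxation}
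\begin{equation}\label{eq:lp}
\LP\coloneq\min\bigl\{c^Tx\;:\;x\in\R^E_{\ge0},\ \ x(\delta(S))\ge r(u,v)\ \text{ for all } S\subseteq V,\ u\in S,\ v\notin S\bigr\}\enspace.
\end{equation}

Jain~\cite{Jain01} showed how to find a solution of cost at most $2\cdot\LP$, and understanding when this factor can be beaten has been a central goal of the area since. Most progress concerns a single unit of connectivity. For increasing the edge-connectivity of a graph by one, a problem in which parallel copies make no difference, Cecchetto, Traub, and Zenklusen~\cite{CTZ21} obtained the ratio $1.393$ for unit costs, and Traub and Zenklusen~\cite{TZ23} obtained $1.5+\eps$ for arbitrary costs. Ratios below $2$ are now also known for Steiner Forest~\cite{AGHJM25,GT25}.

At the other end of the range, one expects rounding to become easier when requirements are large. Pritchard~\cite{Pri10} conjectured that the \emph{uniform} case $r\equiv k$ admits a $(1+O(1/k))$-approximation. Karlin, Klein, Oveis Gharan, and Zhang~\cite{KKOZ22} reached $1+O(1/\sqrt k)$, and Hershkowitz, Klein, and Zenklusen~\cite{HKZ24} proved the conjecture. Kumar and Swamy~\cite{KS25} simplified and sharpened this result, and asked whether guarantees of this kind extend to more general survivable network design problems.

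The known proofs rely on uniformity. They only have to protect cuts whose value is close to that of a global minimum cut, and such cuts are highly structured. With general requirements, a pair may need far more than $k$ paths. These paths may run through long stretches of vertices with much smaller requirements, where small rounding errors can add up. The pair may also have exponentially many minimum cuts. Random sampling~\cite{Kar99} is insensitive to these issues, but it needs connectivity of order $\log|V|$. This leaves the question whether any \emph{constant} lower bound on the requirements allows for beating Jain's factor. We show that it does, and that the ratio even tends to $1$.

\subsection{Our results}

All our algorithms are deterministic, and their running time is polynomial in the input size and $1/\eps$. The following is our main result.

\begin{theorem}\label{thm:main}
Let $k\ge2$. For SNDP instances in which every nonzero requirement is at least $k$, one can efficiently compute a solution of cost at most
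\[
\Bigl(1+O\bigl((\log k/k)^{1/7}\bigr)\Bigr)\cdot\LP\enspace.
\]
If the demand pairs form a connected graph on the terminals, the exponent improves to $1/5$.
\end{theorem}

In particular, there is an absolute constant $k_0$ such that Jain's factor can be improved on all instances with nonzero requirements at least $k_0$. To the best of our knowledge, no ratio below $2$ was known for this class, whatever the constant $k_0$. A ratio of the form $1+k^{-\Theta(1)}$ is the best one can hope for, because already the uniform case is NP-hard to approximate within $1+\Omega(1/k)$~\cite{HKZ24}.

Theorem~\ref{thm:main} follows from a bound that holds for every instance. Let $\SF$ be the minimum cost of a forest that connects each demand pair.

\begin{theorem}\label{thm:additive}
For any SNDP instance and $\eps\in(0,1)$, one can efficiently compute a solution of cost at most
\[
(1+\eps)\cdot\LP+O\bigl(\eps^{-6}\log(2/\eps)\bigr)\cdot\SF\enspace.
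\]
\end{theorem}

Thus the integrality gap of~\eqref{eq:lp} can be bounded away from $1$ only if the first unit of connectivity accounts for a constant share of the cost.

Behind both results lies a rounding theorem that protects all cuts at once. We say that $h\in\R^E_{\ge0}$ \emph{dominates} $x\in\R^E_{\ge0}$ \emph{on cuts} if $h(\delta(S))\ge x(\delta(S))$ for all $S\subseteq V$. We denote by $\mst(G)$ the cost of a minimum spanning tree of $G$.

\begin{theorem}\label{thm:cuts}
Given a connected graph $G=(V,E)$, rational $c,x\in\R^E_{\ge0}$, and $\eps\in(0,1)$, one can efficiently compute $h\in\Z^E_{\ge0}$ that dominates $x$ on cuts and satisfies
\[
c^Th\le(1+\eps)\cdot c^Tx+O\bigl(\eps^{-4}\log(2/\eps)\bigr)\cdot\mst(G)\enspace.
\]
\end{theorem}

Because no uncrossing is involved, Theorem~\ref{thm:cuts} applies to arbitrary cut requirements; see Section~\ref{sec:further}.

Our results have three limitations. They do not beat the factor $2$ when requirements are small. Our exponents are weaker than the exponent $1$ known in the uniform case. Finally, they need parallel copies, and Proposition~\ref{prop:capacity} shows that this is unavoidable.

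\subsection{Further related results}

In the uniform case, Kumar and Swamy~\cite{KS25} obtain the ratio $1+2/k$ for even $k$ and $1+3/k$ for odd $k$; see also~\cite{Nutov25}. Fu, Klein, and Koh~\cite{FKK26} recently showed that a fractionally $3$-edge-connected graph can be rounded to a $2$-edge-connected one at no extra cost. The uniform results carry over to a single group of terminals with one common requirement by the parsimonious property of Goemans and Bertsimas~\cite{GB93}. For weighted tree augmentation, Cohen-Addad, Drygala, Klein, and Svensson~\cite{CDKS26} obtained a ratio below $1.49$, and Alimi, Byrka, and M\"omke~\cite{ABM26} proved that the cut relaxation has integrality gap below $2$. Hajiaghayi and Yun~\cite{HY26} broke the factor $2$ for minimum-cost strongly connected subgraphs.

Our proofs draw on several earlier ideas. We use the greedy spanner of Alth\"ofer et al.~\cite{ADDJS93} and the sparsification theorem of Batson, Spielman, and Srivastava~\cite{BSS12}. That sparsification can also preserve costs was shown by de Carli Silva, Harvey, and Sato~\cite{dCSHS16}. Our bound on net sizes (Lemma~\ref{lem:nets}) is in the spirit of the potential arguments for light spanners by Chechik and Wulff-Nilsen~\cite{CW18}, Borradaile, Le, and Wulff-Nilsen~\cite{BLW19}, and Le and Solomon~\cite{LS23}. It may well be derivable from their framework, but we give a direct proof. Splitting an instance into parts with cheap spanning trees is the strategy of Bateni, Hajiaghayi, and Marx~\cite{BHM11} for Steiner Forest. Our splitting is guided by small cuts, as in Lau's work on packing Steiner forests~\cite{Lau05}.

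\subsection{Organization of paper}

Section~\ref{sec:overview} gives an overview, states the two key lemmas, and derives Theorem~\ref{thm:main}. Section~\ref{sec:reduction} reduces Theorem~\ref{thm:additive} to Theorem~\ref{thm:cuts}. Section~\ref{sec:rounding} proves Theorem~\ref{thm:cuts}, using a bound on net sizes that we establish in Section~\ref{sec:nets}. Section~\ref{sec:further} discusses other cut requirements and the role of parallel copies.

\section{Overview of our approach}\label{sec:overview}

For $x\in\R^E_{\ge0}$ and distinct $u,v\in V$, let $\lambda_x(u,v)$ be the minimum of $x(\delta(S))$ over all $S$ with $u\in S$ and $v\notin S$. We set $\lambda_x(u,u)=\infty$. Since $\lambda_x(u,w)\ge\min\{\lambda_x(u,v),\lambda_x(v,w)\}$, the relation $\lambda_x(u,v)\ge\theta$ is an equivalence relation for every $\theta>0$. We call its classes the \emph{$\theta$-classes} of $x$. We write $\chi^F$ for the characteristic vector of $F$, and use the following classical results.

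\begin{fact}[\cite{AKR95,GW95}]\label{fact:forest}
Given a set of vertex pairs, one can efficiently compute a forest $F$ connecting each pair such that $c(F)\le2c^Tx$ for every $x\in\R^E_{\ge0}$ that has $\lambda_x(u,v)\ge1$ for all given pairs.
\end{fact}

\begin{fact}[\cite{GH61}]\label{fact:gh}
If $S$ is a side of a minimum $s$-$t$ cut and $u,v\in S$ are distinct, then some minimum $u$-$v$ cut has a side contained in $S$.
\end{fact}

\begin{fact}[\cite{Mad78}]\label{fact:mader}
Let $w$ be a vertex of a multigraph in which all degrees are even. One can pair up the edges at $w$ and replace each pair $\{a,w\},\{w,b\}$ by $\{a,b\}$ without changing the edge-connectivity between any two vertices other than $w$.
\end{fact}

\begin{fact}[\cite{BSS12}]\label{fact:bss}
Given vectors $b_1,\dots,b_m\in\R^n$, weights $w\in\R^m_{\ge0}$, and $\eps\in(0,1)$, one can efficiently compute $s\in\R^m_{\ge0}$ with $O(n/\eps^2)$ nonzero entries such that
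\[
\sum_jw_jb_jb_j^T\ \preceq\ \sum_js_jb_jb_j^T\ \preceq\ (1+\eps)\sum_jw_jb_jb_j^T\enspace.
\]
\end{fact}

For $C\subseteq V$, let $G_C$ be the complete graph on $C$ whose costs are the distances in $G$. Let $\LP(C)$ be the value of~\eqref{eq:lp} in $G$ when only the demand pairs contained in $C$ are kept. The next lemma combines Theorem~\ref{thm:cuts} with the parsimonious property~\cite{GB93}.

\begin{lemma}\label{lem:cluster}
For any $C\subseteq V$ and $\eps\in(0,1)$, one can efficiently compute a solution for the demand pairs contained in $C$ of cost at most $(1+\eps)\cdot\LP(C)+O(\eps^{-4}\log(2/\eps))\cdot\mst(G_C)$.
\end{lemma}
\begin{proof}
Take a rational solution of value $\LP(C)$, scale it to a multigraph with even multiplicities, and apply Fact~\ref{fact:mader} to the vertices outside $C$ one at a time. By the triangle inequality, this shows that the cut relaxation in $G_C$ has value at most $\LP(C)$. We solve that relaxation and apply Theorem~\ref{thm:cuts} in $G_C$. Then we replace each bought edge by a shortest path in $G$. Such a path crosses every cut that separates its ends, so the result is feasible.
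\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorems~\ref{thm:additive} and~\ref{thm:cuts}]
If $x$ is optimal for~\eqref{eq:lp}, then Fact~\ref{fact:forest} applied to $x/k$ gives $\SF\le2\,\LP/k$. The first claim follows from Theorem~\ref{thm:additive} with $\eps=(\log k/k)^{1/7}$. For the second claim, let $C$ be the set of terminals. Any forest connecting the demand pairs contains a tree that spans $C$, so $\mst(G_C)\le2\,\SF\le4\,\LP/k$. Now apply Lemma~\ref{lem:cluster} with $\eps=(\log k/k)^{1/5}$.
\end{proof}

\subsection{Reduction to instances with a cheap spanning tree}

If the demand pairs form several groups, a tree spanning all terminals can be far too expensive. Solving the groups separately is not an option either, because they may share edges. We therefore keep two groups together when the fractional solution $x$ connects them with value at least a large constant $\theta$. All $\theta$-classes can be spanned at total cost $2c^Tx/\theta$. The following lemma shows that different classes gain little from sharing edges.

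\begin{lemma}\label{lem:separate}
Let $x\in\R^E_{\ge0}$, $\theta>0$, and $\eps\in(0,1)$. There are vectors $x^A\in\R^E_{\ge0}$, one for each $\theta$-class $A$ of $x$, such that
\begin{enumerate}[(i)]
\item $(1-\eps)\sum_Ax^A\le x$, and
\item $\lambda_{x^A}(u,v)\ge\lambda_x(u,v)-3\theta/\eps$ for every class $A$ and all distinct $u,v\in A$.
\end{enumerate}
\end{lemma}

The loss in (ii) does not depend on the requirements. We can thus repair it with $3\theta/\eps$ copies of one forest that connects the demand pairs.

\subsection{Rounding one scale at a time}

Suppose first that all edges have cost about $\sigma$. By Fact~\ref{fact:bss}, we can replace $x$ by a vector with $O(|V|/\eps^2)$ nonzero entries and round these up. The extra cost is $O(\sigma|V|/\eps^2)$, which is $O(\mst(G)/\eps^2)$.

With general costs, there may be many more edges of cost about $\sigma$ than $\mst(G)/\sigma$. We then move their endpoints to a \emph{net}, that is, a maximal set of endpoints at pairwise distance more than $\eps\sigma$. The short paths used for moving are passed on to lower scales. Rounding at scale $\sigma$ now costs $O(\sigma/\eps^2)$ per net point. This is $\mathrm{poly}(1/\eps)\cdot\mst(G)$ for each scale, but the number of scales is unbounded. To avoid paying for every scale, we first route $x$ on a greedy spanner.

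Formally, let all costs be positive and $\eps\in(0,1)$. Scan the edges by nondecreasing cost, and add $e=\{u,v\}$ to an initially empty set $B$ if $B$ contains no $u$-$v$ path of length at most $(1+\eps)c_e$. The edges that join two components when they are added form a minimum spanning tree $T\subseteq B$. Let $d$ be the shortest-path metric of $(V,B)$. For $i\in\Z$ we define
\[
\sigma_i\coloneq2^i\qquad\text{and}\qquad E_i\coloneq\{e\in B\setminus T:\sigma_i\le c_e<2\sigma_i\}\enspace.
\]
Finally, let $N_i$ be a maximal set of endpoints of edges in $E_i$ with pairwise $d$-distance more than $\eps\sigma_i$.

\begin{lemma}\label{lem:nets}
We have $\sum_i\sigma_i|N_i|=O\bigl(\eps^{-2}\log(2/\eps)\bigr)\cdot\mst(G)$.
\end{lemma}

The reason is that every spanner edge is a real shortcut. If $N_i$ is large, then the edges of $E_i$ allow for substantially shortening any tree that passes close to all vertices. The new tree may be at distance $O(\sigma_i)$ from some vertices, but this is negligible a few scales later. The total shortening is at most the length of $T$.

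\section{Reducing to instances with a cheap spanning tree}\label{sec:reduction}

\subsection{Separating the classes}

We peel off one class at a time along a cut $S$ of value less than $\theta$. The remaining classes may need to pass through $S$, so we reserve a flow for them. The next lemma chooses this flow so that it does little harm inside $S$.

\begin{lemma}\label{lem:peel}
Let $y\in\R^E_{\ge0}$ and $\eps\in(0,1)$. Let $S$ be a minimum $s$-$t$ cut with respect to $y$, where $s\in S$, and let $D\coloneq y(\delta(S))$. There are $y^{\mathrm{in}},y^{\mathrm{out}}\in\R^E_{\ge0}$ such that
\begin{enumerate}[(i)]
\item $(1-\eps)y^{\mathrm{in}}+y^{\mathrm{out}}\le y$,
\item $\lambda_{y^{\mathrm{in}}}(u,v)\ge\lambda_y(u,v)-3D/\eps$ for all distinct $u,v\in S$, and
\item $\lambda_{y^{\mathrm{out}}}(u,v)=\lambda_y(u,v)$ for all distinct $u,v\in V\setminus S$.
\end{enumerate}
\end{lemma}
\begin{proof}
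For $v\in S$, let $\beta(v)$ be the $y$-value of the edges from $v$ to $V\setminus S$. A maximum flow from $t$ to $s$ saturates every edge of $\delta(S)$ in the direction of $S$. Hence there is a flow inside $S$, with capacities $y$, that sends $\beta(v)$ units from each $v\in S$ to $s$. Among all such flows, choose $g$ to minimize
\[
\sum_e\max\{|g_e|-\eps y_e,\,0\}\enspace,
\]
where $|g_e|$ is the amount of flow on $e$. Call $e$ \emph{overloaded} if $|g_e|>\eps y_e$.

Define a digraph on $S$ as follows. For an edge $e=\{u,v\}$ inside $S$ with $y_e>0$, it contains the arc $(u,v)$ if the signed flow from $u$ to $v$ on $e$ is less than $\eps y_e$. Suppose that $e$ is overloaded, with flow from $u$ to $v$. Then the digraph has no $u$-$v$ path, because rerouting a little flow from $e$ to this path would improve $g$. So every overloaded edge joins two different strongly connected components.

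Number these components $R_1,\dots,R_p$ such that no arc leaves any of the sets $Y_j\coloneq R_1\cup\dots\cup R_j$. Every edge $e$ between $Y_j$ and $S\setminus Y_j$ carries at least $\eps y_e$ units out of $Y_j$, and the net flow out of $Y_j$ is at most $D$. These edges thus have total $y$-value at most $D/\eps$. Each edge of $\delta(R_j)$ lies in $\delta(S)$ or is an edge of this kind for $Y_{j-1}$ or $Y_j$. Therefore
\begin{equation}\label{eq:ring}
y(\delta(R_j))\le D+2D/\eps\le3D/\eps\qquad\text{for all }j\enspace.
\end{equation}

Let $y^{\mathrm{in}}_e\coloneq y_e$ if both ends of $e$ lie in the same $R_j$, and $y^{\mathrm{in}}_e\coloneq0$ otherwise. Let $y^{\mathrm{out}}_e\coloneq|g_e|$ if both ends of $e$ lie in $S$, and $y^{\mathrm{out}}_e\coloneq y_e$ otherwise. Property (i) holds because no edge inside a component is overloaded.

For (ii), let $u\in R_j$, and let $U$ be any set with $u\in U$ and $v\notin U$. The set $U\cap R_j$ also separates $u$ from $v$. By~\eqref{eq:ring},
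\[
\lambda_y(u,v)\le y(\delta(U\cap R_j))\le y^{\mathrm{in}}(\delta(U))+3D/\eps\enspace.
\]

For (iii), let $U$ separate $u,v\in V\setminus S$. By complementing, we may assume $s\in U$. The edges of $\delta(U\cup S)$ with an end in $U$ belong to $\delta(U)$, and $y^{\mathrm{out}}$ agrees with $y$ on them. All other edges of $\delta(U\cup S)$ have an end in $S\setminus U$, so their $y$-value is at most $\beta(S\setminus U)$. Because $s\notin S\setminus U$, the flow $g$ sends $\beta(S\setminus U)$ units from $S\setminus U$ to $S\cap U$, and it does so on further edges of $\delta(U)$. Hence
\[
y^{\mathrm{out}}(\delta(U))\ge y(\delta(U\cup S))\ge\lambda_y(u,v)\enspace.
\]
Together with $y^{\mathrm{out}}\le y$, this gives (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separate}]
We maintain a union $X$ of unprocessed classes and a vector $y$ with $\lambda_y(u,v)=\lambda_x(u,v)$ for all $u,v\in X$. Initially $X=V$ and $y=x$. If $X$ is a single class, we set $x^X\coloneq y$ and stop.

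Otherwise, consider all pairs $s,t\in X$ with $\lambda_y(s,t)<\theta$ and all their minimum $s$-$t$ cuts $S\ni s$. Choose them such that $|S\cap X|$ is smallest. We claim that $A\coloneq S\cap X$ is a class. It is a union of classes because $y(\delta(S))<\theta$. Suppose it contained vertices $u,v$ of different classes. By Fact~\ref{fact:gh}, some minimum $u$-$v$ cut has a side inside $S$. This side misses $u$ or $v$, which contradicts the choice of $S$.

We apply Lemma~\ref{lem:peel}, set $x^A\coloneq y^{\mathrm{in}}$, and continue with $X\setminus A$ and $y^{\mathrm{out}}$. Property (iii) of that lemma maintains the invariant. Its properties (i) and (ii) give the two claims, since $D<\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:additive}}

We may assume $\eps\le1/4$. Let $\theta\coloneq\lceil\eps^{-5}\log(2/\eps)\rceil$. The algorithm has four steps.
\begin{enumerate}[(1)]
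\item Use Fact~\ref{fact:forest} to compute a forest $F$ that connects the demand pairs and has $c(F)\le2\,\SF$.
\item Compute an optimal solution $x^*$ of~\eqref{eq:lp}, and set $x\coloneq x^*+\theta\chi^F$.
\item Use Fact~\ref{fact:forest} to compute a forest $F'$ that connects any two vertices in the same $\theta$-class of $x$. Let $\mathcal C$ be the partition of $V$ into the components of $(V,F')$.
\item Apply Lemma~\ref{lem:cluster} to every $C\in\mathcal C$, and return the sum of the solutions.
\end{enumerate}

\smallskip
Each component of $F$ lies in one $\theta$-class, and each class lies in one member of $\mathcal C$. Hence every demand pair lies in a member of $\mathcal C$, and the output is feasible. Fact~\ref{fact:forest} applied to $x/\theta$ gives
\begin{equation}\label{eq:trees}
\sum_{C\in\mathcal C}\mst(G_C)\le c(F')\le\frac2\theta\,c^Tx\enspace.
\end{equation}

Let $x^A$ be the vectors from Lemma~\ref{lem:separate}, and let $F_A$ be the set of edges of $F$ inside the class $A$. The vector $x^A+(3\theta/\eps)\chi^{F_A}$ meets the requirement of every demand pair in $A$. Summing these vectors over the classes in each $C\in\mathcal C$, we obtain
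\begin{equation}\label{eq:lps}
\sum_{C\in\mathcal C}\LP(C)\le\frac{c^Tx}{1-\eps}+\frac{3\theta}{\eps}\,c(F)\enspace.
\end{equation}

By Lemma~\ref{lem:cluster}, \eqref{eq:trees}, \eqref{eq:lps}, and the choice of $\theta$, the output costs at most
\[
(1+O(\eps))\,c^Tx+O(\theta/\eps)\,c(F)\ \le\ (1+O(\eps))\,\LP+O(\theta/\eps)\,\SF\enspace,
\]
where we used $c^Tx=\LP+\theta\,c(F)$. Dividing $\eps$ by a constant completes the proof.\qed

\section{Rounding all cuts simultaneously}\label{sec:rounding}

In this section we prove Theorem~\ref{thm:cuts}, assuming Lemma~\ref{lem:nets}. We buy $\lceil x(E)\rceil$ copies of every edge of cost zero. This takes care of all cuts that contain such an edge, so we can contract these edges and assume $c>0$. We also assume $\eps\le1/4$, and use the notation $B$, $T$, $d$, $E_i$, and $N_i$ from Section~\ref{sec:overview}.

We maintain an integral vector $h$ and a fractional vector $z$ supported on $B$, with the invariant that \emph{$h+z$ dominates $x$ on cuts}. Initially $h=0$. To obtain the initial $z$, we move the value $x_e$ of each edge $e$ to a path in $B$ of length at most $(1+\eps)c_e$ between the ends of $e$. This establishes the invariant, and $c^Tz\le(1+\eps)c^Tx$.

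\subsection{Processing one scale}

We process the nonempty sets $E_i$ in decreasing order of $i$. Consider an edge $e=\{u,v\}\in E_i$. By the maximality of $N_i$, there are points $a(u),a(v)\in N_i$ and paths $P_u,P_v\subseteq B$ of length at most $\eps\sigma_i$ that join $u$ to $a(u)$ and $v$ to $a(v)$. These paths only use edges of $T$ and of sets $E_j$ with $j<i$. Together with $e$, they form a walk $W_e$ from $a(u)$ to $a(v)$ whose length $\ell_e$ satisfies
\[
\ell_e\le(1+2\eps)c_e\le4\sigma_i\enspace.
\]

Let $\bar e\coloneq\{a(u),a(v)\}$, which we regard as an edge, possibly a loop, of an auxiliary multigraph on $N_i$. Choose a rational number $\gamma_e$ with $\ell_e\le\gamma_e^2\le(1+\eps)\ell_e$. We apply Fact~\ref{fact:bss} with the weights $z_e$ to the vectors
\[
b_e\coloneq\bigl(\chi^{\{a(u)\}}-\chi^{\{a(v)\}},\ \gamma_e\bigr)\in\R^{N_i}\times\R\qquad(e\in E_i)\enspace.
\]
This yields weights $s_e\ge0$, of which $O(|N_i|/\eps^2)$ are nonzero. Evaluating the quadratic forms at the vectors $(\chi^{S\cap N_i},0)$ and $(0,1)$ gives
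\begin{align}
\sum_{e\in E_i:\ \bar e\text{ crosses }S}s_e&\ \ge\sum_{e\in E_i:\ \bar e\text{ crosses }S}z_e\qquad\text{for all }S\subseteq V\enspace,\text{ and}\label{eq:aux}\\
\sum_{e\in E_i}s_e\ell_e&\ \le\ (1+\eps)^2\sum_{e\in E_i}z_e\ell_e\enspace.\label{eq:auxcost}
\end{align}
Then we do the following for every $e=\{u,v\}\in E_i$.
\begin{enumerate}[(1)]
\item Add $\lceil s_e\rceil$ copies of the walk $W_e$ to $h$.
\item Add $z_e(\chi^{P_u}+\chi^{P_v})$ to $z$, and set $z_e$ to zero.
\end{enumerate}

\smallskip
This maintains the invariant. Indeed, consider an edge $e\in E_i\cap\delta(S)$. If $P_u$ or $P_v$ crosses $S$, then step (2) restores the value that $e$ contributed to the cut. Otherwise $\bar e$ crosses $S$. By~\eqref{eq:aux}, step (1) makes up for all edges of this second kind, because $W_e$ crosses every cut that $\bar e$ crosses.

After the last scale, $z$ is supported on $T$. We add $\lceil z_e\rceil$ copies of each $e\in T$ to $h$, and return $h$. By the invariant, it dominates $x$ on cuts.

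\subsection{Bounding the cost}

Let $Z_i$ be the cost of $z$ on $E_i$ just before scale $i$ is processed, and let $Z_T$ be the final cost of $z$ on $T$. Set $Z\coloneq Z_T+\sum_iZ_i$. Then $Z$ equals the initial cost of $z$ plus the cost of everything added in step (2). At scale $i$, that step adds cost at most $2\eps Z_i$. Hence $Z\le(1+\eps)c^Tx+2\eps Z$, that is,
\[
Z\le\frac{1+\eps}{1-2\eps}\,c^Tx\enspace.
\]
By~\eqref{eq:auxcost}, the walks bought at scale $i$ cost at most $(1+\eps)^2(1+2\eps)Z_i+O(\sigma_i|N_i|/\eps^2)$. The final purchase costs at most $Z_T+\mst(G)$. Summing up and using Lemma~\ref{lem:nets}, we get
\begin{align*}
c^Th&\le(1+O(\eps))\,c^Tx+\mst(G)+O(\eps^{-2})\sum_i\sigma_i|N_i|\\
&\le(1+O(\eps))\,c^Tx+O\bigl(\eps^{-4}\log(2/\eps)\bigr)\,\mst(G)\enspace.
\end{align*}
At most $|E|$ scales are nonempty. The entries of $z$ are integer combinations of the entries of $x$ and are bounded by $Z/\min_ec_e$. So the algorithm is efficient. Dividing $\eps$ by a constant proves Theorem~\ref{thm:cuts}.\qed

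\section{Bounding the size of the nets}\label{sec:nets}

It remains to prove Lemma~\ref{lem:nets}. The constructions in this section are only needed for the analysis.

\subsection{Skeletons}

We view a graph with positive edge lengths as a metric space in which every edge is an interval. For a finite tree $K$ viewed in this way, $d_K$ denotes its metric and $\len(K)$ its total length. Let $X_i$ be the space formed by the edges in $T\cup\bigcup_{j<i}E_j$, and let $d_i$ be its shortest-path metric. On vertices we have $d_i\ge d$. Moreover,
\begin{equation}\label{eq:girth}
d_i(u,v)>(1+\eps)c_e\qquad\text{for every }e=\{u,v\}\in E_i\enspace.
\end{equation}
To see this, consider a cycle in $B$ through $e$, and let $f$ be the edge of this cycle that was added to $B$ last. Then $c_f\ge c_e$, and the rest of the cycle is longer than $(1+\eps)c_f$. So the cycle is longer than $(2+\eps)c_e$, which implies~\eqref{eq:girth} because $e$ is not an edge of $X_i$.

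\begin{definition}[skeleton]
A \emph{$\rho$-skeleton at level $i$} is a finite tree $K$ together with a $1$-Lipschitz map $\pi\colon K\to X_i$ such that every vertex of $V$ is within $d_i$-distance $\rho$ of $\pi(K)$.
\end{definition}

The tree $T$ is a $0$-skeleton at every level. A $\rho$-skeleton at level $i$ is also one at every higher level.

\begin{lemma}\label{lem:shorten}
If $K$ is an $(\eps\sigma_i/10)$-skeleton at level $i$, then there is an $8\sigma_i$-skeleton $K'$ at level $i+1$ with
\[
\len(K')\le\len(K)-\frac{\eps^2}{420}\,\sigma_i|N_i|\enspace.
\]
\end{lemma}

Before proving this lemma, we observe that it implies the desired bound.

\begin{proof}[Proof of Lemma~\ref{lem:nets}]
Let $t\coloneq\lceil\log_2(80/\eps)\rceil$, so that $8\sigma_i\le\eps\sigma_{i+t}/10$. Fix a residue class modulo $t$. Starting from $T$, we apply Lemma~\ref{lem:shorten} to the levels $i$ of this class with $E_i\ne\emptyset$, in increasing order. Each resulting skeleton satisfies the assumption of the next application. Since lengths are nonnegative, the sum of $\sigma_i|N_i|$ over the class is at most $420\,\eps^{-2}\,\mst(G)$. The claim follows by summing over the $t$ classes.
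\end{proof}

\subsection{Shortening a skeleton}

We now prove Lemma~\ref{lem:shorten}. Write $\sigma\coloneq\sigma_i$, $\eta\coloneq\eps\sigma/10$, and $n\coloneq|N_i|$. We may assume $n\ge1$.

For every $u\in N_i$, fix an edge $e=\{u,v\}\in E_i$. Choose points $p_u,q_u\in K$ whose images are within $d_i$-distance $\eta$ of $u$ and $v$, respectively. In $X_{i+1}$, these images are joined by a path through $e$ of length at most $\ell_u\coloneq c_e+2\eta\le2.2\,\sigma$. By~\eqref{eq:girth} and the definition of $N_i$,
\begin{align}
d_K(p_u,q_u)&>(1+\eps)c_e-2\eta\ \ge\ \ell_u+6\eta\enspace,\text{ and}\label{eq:shortcut}\\
d_K(p_u,p_{u'})&\ge\eps\sigma-2\eta\ =\ 8\eta\qquad\text{for }u'\in N_i\setminus\{u\}\enspace.\label{eq:apart}
\end{align}
We first prune the short branches of $K$. If this does not save much, then many points $p_u$ lie next to long unbranched paths, and there we use the shortcuts.

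\paragraph{Pruning.}
Root $K$ at any point. Let $K^\circ$ be the subtree formed by the root and all points that have a descendant at distance at least $\sigma$. Set $\Delta\coloneq\len(K)-\len(K^\circ)$. For $a\in K$, let its \emph{projection} $a^\circ$ be the closest point of $K^\circ$. Then $d_K(a,a^\circ)\le\sigma$.

Below each non-root leaf of $K^\circ$ we removed a path of length $\sigma$, and these paths are disjoint. Hence there are at most $\Delta/\sigma$ such leaves. The root, the leaves, and the points of degree at least three cut $K^\circ$ into at most $2\Delta/\sigma$ paths, which we call \emph{branches}.

\paragraph{Selecting intervals.}
We discard elements of $N_i$ in four rounds.
\begin{enumerate}[(1)]\itemsep3pt
\item Discard every $u$ with $d_K(p_u,p_u^\circ)\ge\eta$. For such a $u$, the path of length $\eta$ from $p_u$ toward the root was pruned. These paths are disjoint by~\eqref{eq:apart}, so we discard at most $\Delta/\eta$ elements. The remaining points $p_u^\circ$ have pairwise distance at least $6\eta$.

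\item Discard every $u$ for which $p_u^\circ$ lies on a branch within distance $6\sigma$ of one of its ends. Each end of a branch accounts for at most $\sigma/\eta+1\le11/\eps$ elements, so we discard at most $44\Delta/(\eps\sigma)\le5\Delta/\eta$ in total. If $K^\circ$ is a single point, we instead discard the at most one remaining element. The bound then still holds, because $\Delta=\len(K)>\sigma$ by~\eqref{eq:shortcut}.

For every remaining $u$, the points of $K^\circ$ within distance $6\sigma$ of $p_u^\circ$ form an interval $I_u$ in the interior of a branch.

\item Scan each branch from one end. Keep the first remaining element, discard those whose points $p_u^\circ$ follow within distance $12\sigma$, and repeat. Each kept element accounts for at most $2\sigma/\eta+1\le21/\eps$ elements, including itself. The intervals of the kept elements are disjoint.

\item Discard every $u$ for which the pruned points projecting to $I_u$ have total length at least $\eta$. There are at most $\Delta/\eta$ such elements.
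\end{enumerate}

\smallskip
The number $m$ of remaining elements satisfies
\begin{equation}\label{eq:count}
m\ \ge\ \frac{\eps}{21}\Bigl(n-\frac{6\Delta}{\eta}\Bigr)-\frac\Delta\eta\ \ge\ \frac{\eps n}{21}-\frac{2\Delta}{\eta}\enspace.
\end{equation}
Draw an arc from $u$ to $u'\ne u$ if $q_u^\circ\in I_{u'}$. All out-degrees are at most one, so the underlying graph is $3$-colorable. Thus there is a set $M$ of at least $m/3$ remaining elements such that $q_u^\circ\notin I_{u'}$ for all distinct $u,u'\in M$.

\paragraph{Inserting the shortcuts.}
Starting from $K^\circ$, we process the elements $u\in M$ one at a time. For each of them, we insert a new edge from $p_u^\circ$ to $q_u^\circ$ of length
\[
\ell_u+d_K(p_u,p_u^\circ)+d_K(q_u,q_u^\circ)\enspace,
\]
and delete the interior of a subpath of $I_u$ that starts at $p_u^\circ$. The images of the ends of the new edge are at most this far apart in $X_{i+1}$, so $\pi$ extends to a $1$-Lipschitz map into $X_{i+1}$. By the choice of $M$, the steps for other elements neither delete $q_u^\circ$, nor change $I_u$, nor attach anything to $I_u$. We distinguish two cases.

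\medskip
\noindent\textbf{Case 1:} $q_u^\circ\in I_u$.

By rounds (1) and (4), both $d_K(p_u,p_u^\circ)$ and $d_K(q_u,q_u^\circ)$ are less than $\eta$. The new edge thus has length at most $\ell_u+2\eta$. By~\eqref{eq:shortcut}, the subpath of $I_u$ between $p_u^\circ$ and $q_u^\circ$ has length at least $\ell_u+4\eta$. We delete its interior.

\medskip
\noindent\textbf{Case 2:} $q_u^\circ\notin I_u$.

In the current tree, the path from $p_u^\circ$ to $q_u^\circ$ starts with one half of $I_u$. We delete the interior of this half, which has length $6\sigma$. The new edge has length at most $2.2\,\sigma+\eta+\sigma\le3.3\,\sigma$.

\medskip
In both cases we delete an unbranched part of the cycle closed by the new edge. So we again obtain a tree, and its length decreases by at least $2\eta$.

Let $K'$ be the final tree. Every point of $K$ is within $d_K$-distance $\sigma$ of $K^\circ$. Every point deleted from $K^\circ$ is within $d_K$-distance $6\sigma$ of a point $p_u^\circ$, which belongs to $K'$. Hence every vertex of $V$ is within distance $\eta+7\sigma\le8\sigma$ of the image of $K'$. Finally, using $m\ge0$ and~\eqref{eq:count},
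\[
\len(K)-\len(K')\ \ge\ \Delta+2\eta\cdot\frac m3\ \ge\ \Delta+\frac\eta2\Bigl(\frac{\eps n}{21}-\frac{2\Delta}{\eta}\Bigr)\ =\ \frac{\eps^2}{420}\,\sigma n\enspace.
\]
This proves Lemma~\ref{lem:shorten}, and with it Theorems~\ref{thm:main}, \ref{thm:additive}, and~\ref{thm:cuts}.\qed

\section{Other cut requirements and the role of parallel copies}\label{sec:further}

When all cuts have large requirements, Theorem~\ref{thm:cuts} needs no further assumption on the requirement function.

\begin{corollary}\label{cor:general}
Let $k\ge2$, and let $f$ be any function with $f(S)\ge k$ for all $\emptyset\ne S\subsetneq V$. Given a rational $x\in\R^E_{\ge0}$ with $x(\delta(S))\ge f(S)$ for all these sets, one can efficiently compute $h\in\Z^E_{\ge0}$ that satisfies the same constraints and has
\[
c^Th\le\Bigl(1+O\bigl((\log k/k)^{1/5}\bigr)\Bigr)\,c^Tx\enspace.
\]
\end{corollary}
\begin{proof}
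Fact~\ref{fact:forest} applied to all pairs and to $x/k$ gives $\mst(G)\le2c^Tx/k$. Now apply Theorem~\ref{thm:cuts} with $\eps=(\log k/k)^{1/5}$.
\end{proof}

For example, the corollary covers the augmentation of a given network to arbitrary pairwise connectivities with parallel links, provided that every cut lacks at least $k$ edges.

We conclude with the version of the problem in which each edge can be bought only once. In the uniform case, one can then still achieve connectivity $k-O(1)$ at the cost of the cut relaxation~\cite{HKZ24,KS25}. The following simple example shows that neither this guarantee nor Theorem~\ref{thm:main} holds for general requirements in that version.

\begin{proposition}\label{prop:capacity}
For every $k\ge1$ there is an instance with three terminals and requirement $k$ between any two of them, such that
\begin{enumerate}[(i)]
\item the relaxation~\eqref{eq:lp} with the additional constraints $x\le1$ has value at most $3k/2$, and
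\item every subgraph in which the terminals are pairwise $\ell$-edge-connected costs at least $3\ell-k$.
\end{enumerate}
In particular, connectivity $k$ costs at least $2k$, and cost $3k/2$ only allows for connectivity $5k/6$.
\end{proposition}
\begin{proof}
Let $t_1,t_2,t_3$ be the terminals. For $j=1,\dots,k$, add a triangle $s_{1j}s_{2j}s_{3j}$ with edges of cost $1$, and join each $s_{ij}$ to $t_i$ by an edge of cost $0$. Give value $1/2$ to the triangle edges and value $1$ to all other edges. Each triangle can then carry one unit of flow between any two terminals, which proves (i).

For (ii), note that each $t_i$ needs $\ell$ neighbors $s_{ij}$ that are incident to a bought triangle edge. A triangle with $m_j$ bought edges has at most $m_j+1$ such vertices. Hence $3\ell\le\sum_jm_j+k$.
\end{proof}

\end{document}
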